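\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill\rule{0.5em}{0.5em}\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\TV}{\operatorname{TV}}

\title{Global weak solutions of the 1d Euler--Fourier system\\ with discontinuous data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct global entropy solutions of the 1d Euler--Fourier system, which describes an ideal gas with heat conduction and without viscosity. The data are small in $L^2$, and the specific volume, the velocity and the temperature gradient have small variation on each unit interval. They may have jumps and infinite total variation. This answers the first of Serre's five open problems in compressible fluid dynamics in the regime of small, locally $BV$ data. The solutions are limits of Navier--Stokes solutions as the viscosity vanishes at fixed conductivity. The proof rests on an end-point estimate for the heat equation in which regularity in time replaces regularity in space, an idea taken from Chen, Ha, Hu and Nguyen.
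\end{abstract}

\section{Introduction}
A polytropic ideal gas that conducts heat but has no viscosity is governed by the Euler--Fourier system. In Lagrangian coordinates it reads
\begin{equation}\label{EF}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t+\Big(\frac\theta v\Big)_x=0,\\
&\Big(\frac\theta b+\frac{u^2}2\Big)_t+\Big(\frac{\theta u}v\Big)_x=\frac1b\Big(\frac{\theta_x}v\Big)_x .
\end{aligned}\right.
\end{equation}
The unknowns are the specific volume $v$, the velocity $u$ and the temperature $\theta$. The constant $b>0$ is the ratio of the gas constant to the specific heat. The other physical constants have been scaled out, and the state at infinity is $(1,0,1)$. Conduction smooths $\theta$, but at short wavelengths $(v,u)$ obeys the isothermal Euler equations. A global theory must therefore couple shock waves to a parabolic equation.

Smooth solutions of systems of this type exist globally when the data are small in a high Sobolev norm; see Slemrod \cite{Sl} and Kawashima \cite{Kaw}. Fan and Matsumura \cite{FM} proved the stability of weak smooth shock profiles. For related thermoelastic models, Dafermos--Hsiao \cite{DH} and Hrusa--Messaoudi \cite{HM} showed that steep data produce singularities in finite time. Serre \cite[Problem 1]{Se} asked for a global theory of the Cauchy problem for the 1d Euler--Fourier system, with bounded data of finite energy and entropy. We know of no global existence theorem for \eqref{EF} that admits discontinuous data, even of small size.

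Much more is known for the neighbouring systems. Without conduction, Glimm's theorem \cite{Gl} gives global solutions of small variation. Bianchini and Bressan \cite{BB} obtained them as limits of an artificial viscosity; see also \cite{HJ}. Chen, Kang and Vasseur \cite{CKV} obtained the barotropic ones as Navier--Stokes limits. With viscosity $\eps>0$ and conduction, the system becomes
\begin{equation}\label{NS}
v_t=u_x,\qquad u_t=\sigma_x,\qquad \theta_t=h_x+b\sigma u_x,\qquad\text{where}\quad
\sigma=\frac{\eps u_x-\theta}{v},\quad h=\frac{\theta_x}{v}.
\end{equation}
Its global strong solutions are due to Kazhikhov and Shelukhin \cite{KS,Kaz}, and its limit of zero conductivity is studied in \cite{GJ}. Following the isentropic work of Liu--Yu \cite{LY}, Wang--Yu--Zhang \cite{WYZ} solved \eqref{NS} for data small in $L^1\cap BV$. Chen--Ha--Hu--Nguyen \cite{CHHN} then lowered the regularity of $u_0$ and $\theta_0$. These $BV$ estimates use the smoothing of $u$, and they are not uniform as $\eps\to0$.

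We call $(v,u,\theta)$ an \emph{entropy solution} of \eqref{EF} if $v,v^{-1},\theta,\theta^{-1}$ are positive and bounded, $u$ is bounded, $(v,u,\theta)\in C([0,\infty);L^1_{loc})$, $\theta_x\in L^2((0,\infty)\times\R)$, and both \eqref{EF} and
\begin{equation}\label{ent}
\Big(\log v+\frac{\log\theta}b\Big)_t-\Big(\frac{\theta_x}{bv\theta}\Big)_x\ge\frac{\theta_x^2}{bv\theta^2}
\end{equation}
hold in the sense of distributions. Our main results are the following.

\begin{theorem}\label{thm1}
Let $b>0$. There are $\delta_0,C>0$ such that, if
\begin{equation}\label{data}
\delta:=\|(v_0-1,u_0,\theta_0-1)\|_{L^2}+\sup_{y\in\R}\TV_{[y,y+1]}(v_0,u_0,\theta_0')\le\delta_0,
\end{equation}
then \eqref{EF} has a global entropy solution with data $(v_0,u_0,\theta_0)$. It satisfies
\begin{equation}\label{est}
\|(v-1,u,\theta-1)(t)\|_{L^2\cap L^\infty}+\sup_{y\in\R}\TV_{[y,y+1]}(v,u,\theta)(t)\le C\delta\qquad\text{for all }t\ge0 .
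\end{equation}
The heat flux $\theta_x/v$ has variation at most $C\delta$ in each unit square of $(0,\infty)\times\R$. Moreover,
\begin{equation}\label{decay}
\lim_{t\to\infty}\ \sup_{y\in\R}\|(v-1,u,\theta-1)(t)\|_{L^1(y,y+1)}=0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Assume \eqref{data}, and solve \eqref{NS} with the data mollified at scale $\eps$. There is $\eps_0=\eps_0(b)>0$ such that these solutions satisfy \eqref{est} for $0<\eps\le\eps_0$, with $C$ independent of $\eps$. Every sequence $\eps\to0$ has a subsequence along which they converge in $C([0,\infty);L^1_{loc})$ to a solution as in Theorem \ref{thm1}.
\end{theorem}

Let us comment on the assumptions. The functions $v_0$, $u_0$ and $\theta_0'$ may have jumps. No $L^1$ norm and no global variation is assumed finite. Asking one more derivative of $\theta_0$ matches the structure of a shock of \eqref{EF}, across which $\theta$ is continuous and $\theta_x$ jumps. We do not prove uniqueness, and we do not treat large data or data that are merely bounded. In that generality Serre's problem is not settled here.

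The main difficulty is an end-point estimate. The temperature creates acoustic waves at the rate $\iint|\theta_{tx}|$, and $Z=\theta_t$ solves, to leading order,
\begin{equation}\label{toy}
Z_t-Z_{xx}=-J_x,\qquad J\in L^\infty_tL^1_x .
\end{equation}
We need $Z_x\in L^1_{t,x}$, and this is false for general $J$. The same obstruction appears in \cite{CHHN}. It is removed there by observing that the rough coefficient, and hence the forcing, is H\"older continuous \emph{in time} with values in the end-point space. (The abstract form of this estimate goes back to \cite{DG}.) We follow this idea, but it has to be modified. A moving shock makes $J$ a moving Dirac mass, which is not even continuous in time in the norm of measures. The regularity in time that survives is
\[
J_t=F_x+\nu,\qquad F,\nu\in L^1_{t,x},
\]
and Lemma \ref{endpoint} shows that it suffices.

The term $\nu$ consists of Jacobians such as $\sigma_tu_x-\sigma_xu_t$, which vanish on travelling waves. To bound them uniformly in $\eps$ we use the time variable again. The linearized stress law is an ordinary differential operator $L$ in $t$, and its square root $K=L^{-1/2}$ is explicit. With $K$ we split the acoustic part into two one-way equations. Read as evolutions in $x$, they are the forward equations of jump processes.

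Several ingredients of this step have known models. One-way factorization is classical for linear waves \cite{EM}. Our two quadratic estimates correspond to Glimm's interaction potential \cite{Gl} and to the area functional of \cite{BB}. We prove the second by antisymmetrization \cite{KM} and Doeblin's coupling \cite{Li}. The change of unknown that shares the thermal damping between the two equations follows Dafermos \cite{Da}.

Section \ref{sec2} contains the linear estimates and the main Lemma \ref{main}. In Section \ref{sec3} we bound the solutions of \eqref{NS} uniformly in $\eps$. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec4}.

\section{Main lemma and its proof}\label{sec2}
We begin with the notation. Put $\beta=b/2$. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $b$. We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$.

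Fix a time $T$. A \emph{box} is a set $(t_0-1,t_0)\times(x_0,x_0+1)$ with $t_0\le T$. The symbols
\[
\|F\|_q,\qquad \|F\|_{L^q_tL^r_x},\qquad \|F\|_{L^r_xL^q_t}
\]
denote the \emph{supremum over all boxes} of the corresponding norm on the box. Functions defined for $t\ge0$ count as zero for $t<0$. For a function of $x$ alone, $|F|_1=\sup_{x_0}\int_{x_0}^{x_0+1}|F|$.

Let $H(t,x)=e^{-t}(4\pi t)^{-1/2}e^{-x^2/4t}$, and set
\[
\cH f(t)=\int_0^tH(t-s)*f(s)\,ds,\qquad [f]=\|\cH f\|_{6/5}+\|\partial_x\cH f\|_{6/5}.
\]

\begin{lemma}\label{heat}
We have
\[
\|H*f_0\|_{6/5}+\|\partial_xH*f_0\|_{6/5}\lesssim|f_0|_1,\qquad [f]\lesssim\|f\|_1,\qquad
\|(\partial_t+1)\cH f\|_{6/5}\lesssim\|f\|_{6/5}.
\]
If $0<\lambda<1$ and $\partial\in\{\partial_t,\partial_x\}$, then
\begin{equation}\label{interp}
[\partial F]\le C\lambda^{1/4}\|\partial F\|_1+C_\lambda\big(\|F\|_1+|F(0)|_1\big).
\end{equation}
\end{lemma}
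\begin{proof}
Away from the origin, $H$ and its derivatives decay exponentially, so the contributions of distant boxes can be summed. Also $\|(H,H_x)\|_{L^{6/5}((0,\lambda)\times\R)}\lesssim\lambda^{1/4}$. The first two bounds follow from Young's inequality. The third follows from the $L^{6/5}$ theory of the heat equation \cite[Chapter IV]{LSU}. For \eqref{interp}, use Young's inequality for the kernel $(1-\chi(t/\lambda))H$, and integrate by parts against the smooth kernel $\chi(t/\lambda)H$.
\end{proof}

The next lemma is our version of the end-point estimate of \cite{CHHN}. Every norm of $J$ and $F$ on the right is controlled by an $L^1$ norm.

\begin{lemma}\label{endpoint}
Suppose that smooth functions with bounded derivatives on $[0,T]\times\R$ satisfy
\begin{equation}\label{ZQ}
Z_t=Q_x+f_1,\qquad Z_x=Q+I+J,\qquad J_t=F_x+f_2 .
\end{equation}
Then
\[
\|Z\|_{6/5}+\|Q\|_{6/5}\lesssim|Z(0)|_1+|J(0)|_1+\|I\|_{6/5}+\|(f_1,f_2)\|_1+[Z]+[J]+[F].
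\]
\end{lemma}
\begin{proof}
Since $Z_t-Z_{xx}+Z=Z+f_1-(I+J)_x$, we have
\[
Z=H*Z(0)+\cH(Z+f_1)-\partial_x\cH(I+J).
\]
Insert this in $Q=Z_x-I-J$ and use $1+\partial_x^2\cH=(\partial_t+1)\cH$. This gives
\[
Q=\partial_xH*Z(0)+\partial_x\cH(Z+f_1)-(\partial_t+1)\cH I-\cH J-\partial_t\cH J .
\]
In the last term we move the time derivative onto $J$:
\[
\partial_t\cH J=H*J(0)+\partial_x\cH F+\cH f_2 .
\]
Lemma \ref{heat} now bounds each term.
\end{proof}

We turn to the acoustic part. Let $\eta_0\le\frac18$ be a small absolute constant, fixed in Lemma \ref{jump}, and let $0<\eps\le\eps_0:=\min\{1,\eta_0/b\}$. For the rest of this section, $v$ and $P$ are smooth functions with bounded derivatives on $(-\infty,T]\times\R$ such that
\begin{equation}\label{hyp}
|v-1|+|P-1|\le\eta_0,\qquad \eps|v_t|\le1 .
\end{equation}
Let $\cS$ be the class of smooth functions with bounded derivatives on this set that vanish for $t\le-1$. For each $x$, let $\tau$ be a primitive of $v$ in $t$. Define
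\begin{equation}\label{LK}
\begin{gathered}
Lf=\frac{\eps f_t+Pf}{v},\qquad Kf(t)=\int_{-\infty}^tK(t,s)f(s)\,ds,\\
K(t,s)=\frac{v(s)\,E(t,s)}{\sqrt{\pi\eps(\tau(t)-\tau(s))}},\qquad E(t,s)=\exp\Big(-\frac1\eps\int_s^tP\Big).
\end{gathered}
\end{equation}
The operator $L^{-1}$ has the kernel $L^{-1}(t,s)=\eps^{-1}v(s)E(t,s)$. The formula $\int_0^1(y(1-y))^{-1/2}dy=\pi$ gives $K^2=L^{-1}$. Hence $K$ maps $\cS$ onto itself, with inverse $\Lambda=KL=LK$. Also $\|Kf\|_1\lesssim\|f\|_1$.

Let $K'[\phi,\psi]$ be the derivative of $K$ with respect to $(v,P)$ in the direction $(\phi,\psi)$. Its kernel is
\begin{equation}\label{Kprime}
K(t,s)\Big(\frac{\phi(s)}{v(s)}-\frac{\int_s^t\phi}{2\int_s^tv}-\frac1\eps\int_s^t\psi\Big).
\end{equation}
By translation invariance, the commutators of $K$ with $\partial_x$ and $\partial_t$ are
\[
K_x=K'[v_x,P_x],\qquad K_t=K'[v_t,P_t].
\]
Those of $\Lambda$ are $\Lambda_x=-\Lambda K_x\Lambda$ and $\Lambda_t=-\Lambda K_t\Lambda$.

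We write $(A\otimes B)(r,s,x)=A(r,x)B(s,x)$ and $A\wedge B=A\otimes B-B\otimes A$. With the weight $W(z)=(\eps|z|)^{-1/2}e^{-|z|/4\eps}$, set
\[
\la G\ra=\sup_{t_0\le T,\ x_0}\int_{x_0}^{x_0+1}\iint_{r,s\le t_0}e^{\beta(r+s-2t_0)}\,W(r-s)\,|G(r,s,x)|\,dr\,ds\,dx .
\]
This quantity is symmetric in $(r,s)$. Since $\int W\lesssim1$, a decomposition into boxes gives
\begin{equation}\label{prod}
\la A\otimes B\ra\lesssim\min\big\{\|A\|_{L^1_xL^\infty_t}\|B\|_{L^\infty_xL^1_t},\ \|A\|_{L^1_tL^\infty_x}\|B\|_{L^\infty_tL^1_x}\big\}.
\end{equation}
Since $E(t,s)\le e^{-3(t-s)/4\eps}$ and $b\eps\le\frac18$, we also have
\begin{equation}\label{diag}
\Big\|\int_{-\infty}^t\big(K(t,r)+L^{-1}(t,r)\big)|G(t,r,x)|\,dr\Big\|_1\lesssim\la G\ra .
\end{equation}

In the next lemma an operator of order zero is bounded in $L^1$. Here too the reason is that its coefficient is regular in time.

\begin{lemma}\label{bilinear}
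Let $\phi_i,\psi_i$ be finitely many smooth functions with bounded derivatives, and let $f_i\in\cS$. Put
\[
B=\sum_iK'[\phi_i,\psi_i]f_i,\qquad \Gamma_1=\sum_iL\phi_i\otimes f_i,\qquad\Gamma_2=\sum_i\psi_i\otimes f_i .
\]
Then $\|B\|_1+\|\Lambda B\|_1\lesssim\la\Gamma_1\ra+\la\Gamma_2\ra$.
\end{lemma}
\begin{proof}
It suffices to bound $\Lambda B$. Fix $x$, and let $\Phi=\sum_i(\phi_i/v)\otimes f_i$. By \eqref{Kprime}, $B(t)=\int K(t,s)m(t,s)\,ds$ with
\[
m(t,s)=\Phi(s,s)-\frac{\int_s^t\Phi(r,s)\,d\tau(r)}{2(\tau(t)-\tau(s))}-\frac1\eps\int_s^t\Gamma_2(r,s)\,dr .
\]
Thus $m(s,s)=\frac12\Phi(s,s)$, and an integration by parts gives
\begin{equation}\label{mt}
|m_t(t,s)|\lesssim\frac1{(t-s)^2}\int_s^t(r-s)|\Phi_r(r,s)|\,dr+\frac{|\Gamma_2(t,s)|}\eps .
\end{equation}
For $0<c<d$ we have
\[
\int_c^d\frac{dy}{y\sqrt{(d-y)(y-c)}}=\frac\pi{\sqrt{cd}},\qquad \int_c^\infty\frac{\sqrt c\,dy}{y\sqrt{y-c}}=\pi .
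\]
The first formula shows that, for $s<r<t$,
\[
K(t,s)=\int_r^tK(t,y)\,\omega(y;r,s)\,dy,\qquad
\omega=\frac{v(s)E(y,s)\sqrt{\tau(r)-\tau(s)}}{\pi(\tau(y)-\tau(s))\sqrt{\tau(y)-\tau(r)}} .
\]
The second shows that $\int_r^Te^{b(y-s)}\omega\,dy\lesssim e^{-(r-s)/2\eps}$. Writing $m(t,s)=m(s,s)+\int_s^tm_t(r,s)\,dr$, we obtain
\[
\Lambda B(y)=m(y,y)+\iint_{s<r<y}m_t(r,s)\,\omega(y;r,s)\,dr\,ds .
\]
By \eqref{mt} and Fubini's theorem, for $t_0\le T$,
\[
\int_{-\infty}^{t_0}e^{by}|\Lambda B|\,dy\lesssim\int_{-\infty}^{t_0}e^{bs}\Big(|\Phi(s,s)|+\int_s^{t_0}\frac{e^{-(r-s)/2\eps}}\eps\big(\eps|\Phi_r|+|\Gamma_2|\big)(r,s)\,dr\Big)ds .
\]
The definition of $L$ and \eqref{hyp} give
\[
\eps|\Phi_r|\lesssim|\Gamma_1|+|\Phi|,\qquad|\Phi(r,s)|\lesssim\int_{-\infty}^r\frac{e^{-3(r-y)/4\eps}}\eps|\Gamma_1(y,s)|\,dy .
\]
Hence
\[
\int_{-\infty}^{t_0}e^{by}|\Lambda B|\,dy\lesssim\iint_{r,s\le t_0}e^{bs}\,\frac{e^{-|r-s|/2\eps}}\eps\,\big(|\Gamma_1|+|\Gamma_2|\big)\,dr\,ds .
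\]
The weight on the right is at most $Ce^{\beta(r+s)}W(r-s)$. It remains to integrate in $x$.
\end{proof}

We now study the one-way equations. In the next lemma only, $\|\cdot\|$ is the norm of $L^1((-\infty,T)\times\R)$.

\begin{lemma}\label{jump}
Let $\eta_0$ be small enough, and assume only $|v-1|+|P-1|\le2\eta_0$ in place of \eqref{hyp}. Let $A,B\in\cS$ decay exponentially in $x$, together with their first derivatives. For $j,l\in\{1,-1\}$, put $S_A=A_x+j(KA)_t$ and $S_B=B_x+l(KB)_t$. Then
\begin{gather}
\sup_x\int_{-\infty}^T|A|\,dt+\sup_{t\le T}\int_\R|KA|\,dx\lesssim\|S_A\|,\qquad\|A\|\lesssim\|(T+\eps-t)S_A\|,\label{j1}\\
\int_\R\iint_{r,s\le T}W(r-s)|G|\,dr\,ds\,dx\lesssim\|S_A\|\,\|S_B\|,\label{j2}
\end{gather}
where $G=A\otimes B$ if $j\ne l$, and $G=A\wedge B$ if $j=l$.
\end{lemma}
\begin{proof}
By scaling we may take $\eps=1$, and by reflection $j=1$. Extend $v$ and $P$ to $t>T$ as constants in time. Let $K_0(a)=e^{-a}/\sqrt{\pi a}$ and
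\[
k(t,s)=-\partial_tK(t,s)=K(t,s)\Big(P(t)+\frac{v(t)}{2(\tau(t)-\tau(s))}\Big)>0 .
\]
Then
\begin{equation}\label{ratio}
e^{-C\eta_0(1+a)}\le\frac{K(s+a,s)}{K_0(a)},\ \frac{k(s+a,s)}{-K_0'(a)}\le e^{C\eta_0(1+a)}\qquad(a>0).
\end{equation}

\emph{Step 1: a jump process.} Let $K_n=\min\{K,n\}$ and $k_n=-\partial_tK_n\ge0$. Then
\[
-(K_nA)_t=\int_{-\infty}^tk_n(t,s)A(s)\,ds-nA(t),\qquad\int_s^\infty k_n(t,s)\,dt=n .
\]
So $A_x+(K_nA)_t=0$ is the forward equation of a Markov process $\xi_x\in\R$, in which $x$ plays the role of time. The process jumps from $s$ to $t>s$ at rate $k_n(t,s)\,dt$. Its generator is
\[
\cG\varphi(s)=\int_s^\infty(\varphi(t)-\varphi(s))\,k_n(t,s)\,dt=\int_s^\infty K_n(t,s)\,d\varphi(t).
\]
Let $\cP_{x,x'}$ denote its transition operators, acting on measures.

Put $S_A^n=(A_x+(K_nA)_t)\mathbf 1_{t<T}$. For $t\le T$ we have $|(\partial_t+\partial_s)K|\le C(v,P)K$. Hence $((K-K_n)A)_t\to0$ in $L^1$, and $\|S_A^n-S_A\|\to0$. Define
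\[
A^n(x)=\int_{-\infty}^x\cP_{x',x}S_A^n(x')\,dx',\qquad\bar A(x)=\int_{-\infty}^x\cP_{x',x}|S_A^n(x')|\,dx' .
\]
Then $|A^n|\le\bar A$. For $t<T$ we have $A^n=A$, because the equation restricted to $t<T$ is closed and contractive in $L^1$. Define $B^n$ and $\bar B$ in the same way, with $x$ reversed if $l=-1$. It suffices to prove bounds for $A^n$ and $B^n$ that are uniform for large $n$, and then to let $n\to\infty$.

\emph{Step 2: proof of \eqref{j1}, and of \eqref{j2} for $j\ne l$.} Test the equation of $\bar A$ with $\varphi=1$, $\varphi=\mathbf 1_{t\le t_0}$ and $\varphi=(T+1-t)_+$. In these three cases, respectively,
\[
\cG\varphi=0,\qquad \cG\varphi(s)=-K_n(t_0,s)\mathbf 1_{s\le t_0},\qquad\cG\varphi\le-c\,\mathbf 1_{s\le T}.
\]
This proves \eqref{j1}.

Now let $l=-1$ and $\varphi(z)=\mathbf 1_{z>0}+\int_{-\infty}^ze^{-|y|/4}dy$. Then
\[
\frac d{dx}\iint\varphi(r-s)\bar A(r)\bar B(s)=\iint(\cG_r-\cG_s)[\varphi(r-s)]\,\bar A(r)\bar B(s)+\iint\varphi\,\big(|S_A^n|\otimes\bar B-\bar A\otimes|S_B^n|\big).
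\]
Since $\varphi$ is increasing, the two generators contribute with the same sign:
\[
(\cG_r-\cG_s)[\varphi(r-s)]\ge K_n(\max\{r,s\},\min\{r,s\})+ce^{-|r-s|/4}\ge c'\min\{W(r-s),n\}.
\]
Integrating in $x$ gives \eqref{j2}, because $\varphi$ is bounded.

\emph{Step 3: two independent particles.} Let $\xi,\xi'$ be independent copies of the process, started at $r$ and $s$. Their joint generator is $\cG_2=\cG_r+\cG_s$. We need two inequalities in the variable $z=r-s$.

First take $\varphi(z)=1-e^{-|z|/4}$. For $z>0$,
\[
4e^{z/4}\cG_2\varphi\le\int_0^\infty\!K_n(r+a,r)e^{-a/4}da-\int_0^\infty\!K_n(s+a,s)e^{a/4}da+2\int_z^\infty\!K_n(s+a,s)e^{a/4}da .
\]
With $K_0$ in place of $K_n$, the first two terms add up to $(5/4)^{-1/2}-(3/4)^{-1/2}<-\frac14$. By \eqref{ratio} and symmetry, there is an absolute constant $R\ge1$ such that, for small $\eta_0$ and large $n$,
\begin{equation}\label{far}
\cG_2\big(1-e^{-|z|/4}\big)\le-\tfrac1{32}e^{-|z|/4}\qquad\text{for }|z|\ge R .
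\end{equation}

Next fix $0<\rho<1$, and take $\varphi_\rho(z)=\frac12\log(z^2+\rho^2)$ and $d=|z|+\rho$. From now on $n$ is large depending on $\rho$. If the jump density were $k_*(a)=a^{-3/2}/(2\sqrt\pi)$, then $\cG_2\varphi_\rho$ would equal
\[
\frac1{\sqrt\pi}\int_0^\infty\frac{\varphi_\rho'(z+a)-\varphi_\rho'(z-a)}{\sqrt a}\,da
=\sqrt\pi\operatorname{Re}\big[(z-i\rho)^{-1/2}+(-z+i\rho)^{-1/2}\big]\ge cd^{-1/2}.
\]
By \eqref{ratio}, $|k(s+a,s)-k_*(a)|\lesssim\eta_0a^{-3/2}+a^{-5/4}$. By scaling,
\[
\int_0^\infty|\varphi_\rho(z\pm a)-\varphi_\rho(z)|\,a^{-1-\alpha}da\lesssim d^{-\alpha}\qquad\text{for }\alpha=\tfrac12,\tfrac14 .
\]
Replacing $k$ by $k_n$ changes $\cG_2\varphi_\rho$ by $O(1/(n\rho))$. Therefore, for small $\eta_0$,
\begin{equation}\label{near}
\cG_2\varphi_\rho\ge c(|z|+\rho)^{-1/2}-C\qquad\text{for all }z .
\end{equation}
This fixes $\eta_0$.

Suppose now that the particles start at $x$ with $r\le s\le r+R$. Put $d=s-r+\rho$ and $\ell=\sqrt d$. Let $\Delta$ be the displacement of either particle over $[x,x+\ell]$. Then
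\begin{equation}\label{disp}
\mathbb E\log(1+\Delta/d)\le C\ell\int_0^\infty\frac{da}{\sqrt a\,(d+a)}\le C .
\end{equation}
It follows that $\mathbb E\varphi_\rho(\xi_{x+\ell}-\xi'_{x+\ell})-\varphi_\rho(r-s)\le C$. By \eqref{near} and Dynkin's formula,
\begin{equation}\label{occ}
\mathbb E\int_x^{x+\ell}(|\xi-\xi'|+\rho)^{-1/2}dx'\le C .
\end{equation}

By \eqref{disp} there is also a constant $C_1$ with $\mathbb P(\Delta>C_1d)\le\frac12$. Let
\[
E_1=[r,r+(C_1+1)d],\qquad E_2=[r+(C_1+2)d,\ r+(C_1+3)d].
\]
By \eqref{ratio}, $k_n\ge c_0d^{-3/2}$ on $E_2\times E_1$, where $c_0\in(0,\frac14]$ is an absolute constant. Call a jump \emph{marked} if it comes from the part $c_0d^{-3/2}\mathbf 1_{E_2\times E_1}$ of the jump density. Marked jumps have rate at most $c_0/\ell$. At each $x'\in[x,x+\ell]$, either particle is therefore in $E_1$, and has made no marked jump, with probability at least $\frac12-c_0\ge\frac14$. Decomposing according to the first marked jump, we see that the laws of $\xi_{x+\ell}$ and $\xi'_{x+\ell}$ both dominate the measure
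\[
\mu=\frac{c_0}4d^{-3/2}\int_x^{x+\ell}\cP_{x',x+\ell}\mathbf 1_{E_2}\,dx',
\]
whose mass is $c_0/4$. The part $\mu\otimes\mu$ cancels in the wedge product. In total variation norm, therefore,
\begin{equation}\label{doeblin}
\|\cP_{x,x+\ell}\delta_r\wedge\cP_{x,x+\ell}\delta_s\|_{TV}\le2(1-c_1),\qquad c_1=c_0^2/16 .
\end{equation}

\emph{Step 4: proof of \eqref{j2} for $j=l$.} Let $W_\rho(z)=(|z|+\rho)^{-1/2}e^{-|z|/4}$. Fix $X>0$, and for $|x|\le X$ put
\[
\mathcal I(r,s,x)=\int_x^X\iint W_\rho\,d\big|\cP_{x,x'}\delta_r\wedge\cP_{x,x'}\delta_s\big|\,dx' .
\]
Let $\mathcal I^*<\infty$ be the supremum of $\mathcal I$, and let $\mathcal I^*_R$ be its supremum over $|r-s|\le R$.

Every antisymmetric measure $G_0$ equals $\frac12\iint\delta_r\wedge\delta_s\,dG_0(r,s)$. So the same functional of the evolution of $G_0$ is at most $\frac12\|G_0\|_{TV}\,\mathcal I^*$. With \eqref{occ} and \eqref{doeblin}, this gives
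\[
\mathcal I^*_R\le C+(1-c_1)\mathcal I^* .
\]
If $|r-s|>R$, stop the two particles when $|\xi-\xi'|\le R$ for the first time. By \eqref{far}, the expected integral of $W_\rho(\xi-\xi')$ up to that moment is at most $32$. The strong Markov property gives $\mathcal I^*\le64+\mathcal I^*_R$. Hence $\mathcal I^*\le C$, uniformly in $X$, $\rho$ and $n$.

Finally, $A^n\wedge B^n$ solves the forward equation of the pair, and it tends to zero in $L^1$ as $x\to-\infty$. Its source $S_A^n\wedge B^n+A^n\wedge S_B^n$ is antisymmetric, with $L^1$ norm at most $4\|S_A^n\|\|S_B^n\|$. Apply Duhamel's formula, and let $X\to\infty$, $n\to\infty$ and $\rho\to0$, in this order.
\end{proof}

We can now state the main lemma. Put $D=\partial_t+\beta$.

\begin{lemma}\label{main}
Assume \eqref{hyp}, and suppose that $V:=v_t$ and $U$ belong to $\cS$. Define
\begin{gather*}
\Sigma=LV,\qquad f=DV-U_x,\qquad g=DU-\Sigma_x,\\
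R_1=Lv_x-U,\qquad R_2=P_x+U,\qquad R_3=P_t+\Sigma,\\
G_1=U\otimes\Sigma-\Sigma\otimes U,\qquad G_2=U\otimes\Lambda U-\Sigma\otimes K\Sigma .
\end{gather*}
For $j=\pm1$ let $Y_j=\Sigma-j\Lambda U$ and $X_j=KY_j=K\Sigma-jU$. Put
\[
\cN=\sum_{j=\pm1}\ \sum_{A\in\{X_j,Y_j\}}\|A_x+jDKA\|_1 .
\]
Then
\begin{gather}
\|(\Sigma,\Lambda U,K\Sigma,U)\|_{L^\infty_xL^1_t}+\|(V,K\Sigma,U)\|_{L^\infty_tL^1_x}\lesssim\cN,\qquad\la G_1\ra+\la G_2\ra\lesssim\cN^2,\label{m1}\\
\cN\lesssim\|(g,f,\eps f_t)\|_1+\cN^2+\la(R_1,R_2)\otimes(\Sigma,\Lambda U)\ra+\la R_3\otimes(U,K\Sigma)\ra .\label{m2}
\end{gather}
\end{lemma}
\begin{remark}
The constants do not depend on $T$ or $\eps$. The bound on $G_1$ and $G_2$ is used twice. It closes \eqref{m2}, and it supplies the regularity in time required by Lemma \ref{endpoint}.
\end{remark}
\begin{proof}
Let $A\in\{X_j,Y_j\}$ and $S=A_x+jDKA$. For a small $\lambda>0$, put
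\[
\zeta(x)=e^{-\lambda\sqrt{1+(x-x_0)^2}},\qquad\tilde A=e^{\beta t}\zeta A,\qquad \tilde K(t,s)=e^{\beta(t-s)}K(t,s).
\]
The kernel $\tilde K$ is that of \eqref{LK} with $P-\eps\beta$ in place of $P$, so Lemma \ref{jump} applies to it. We have
\[
\tilde S:=\tilde A_x+j(\tilde K\tilde A)_t=e^{\beta t}\zeta S+(\zeta'/\zeta)\tilde A .
\]
Let $m(t)$ be the norm of $\tilde S$ in $L^1((-\infty,t)\times\R)$. The second estimate in \eqref{j1}, with $t$ in place of $T$, gives
\[
m(t)\le C_\lambda e^{\beta t}\cN+C\lambda\Big(\int_{-1}^tm+\eps m(t)\Big).
\]
Fix $\lambda$ with $C\lambda\le\min\{\frac12,\frac\beta4\}$. Gronwall's lemma yields $m(t)\lesssim e^{\beta t}\cN$.

Now apply Lemma \ref{jump} up to each time $t_0\le T$, and take the supremum over $t_0$ and $x_0$. We obtain
\[
\|A\|_{L^\infty_xL^1_t}+\|KA\|_{L^\infty_tL^1_x}\lesssim\cN,\qquad\la X_j\wedge Y_j\ra+\la X_j\otimes Y_{-j}\ra\lesssim\cN^2 .
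\]
This proves \eqref{m1}, because $KY_j=X_j$, $KX_j=V-jKU$, and
\[
4G_1=\sum_{j,l}\big(l\,Y_j\otimes X_l-j\,X_j\otimes Y_l\big),\qquad4G_2=\sum_{j,l}\big(jl\,X_j\otimes Y_l-Y_j\otimes X_l\big).
\]
Indeed, in both sums the terms with $j=l$ equal $\pm X_j\wedge Y_j$.

For \eqref{m2}, use $\Sigma_x=DU-g$, $U_x=DV-f$ and $K\Sigma=\Lambda V$. We find
\begin{align*}
\partial_xX_j&=K_x\Sigma+K(DU-g)-j(DV-f),& jDKX_j&=jDV-K_tU-KDU,\\
\partial_xY_j&=DU-g-j\Lambda_xU-j\Lambda(DV-f),& jDKY_j&=j\Lambda_tV+j\Lambda DV-DU .
\end{align*}
Adding the two identities in each line gives
\begin{align*}
\partial_xX_j+jDKX_j&=-Kg+jf+(K_x\Sigma-K_tU),\\
\partial_xY_j+jDKY_j&=-g+jKLf+j\Lambda(K_x\Lambda U-K_tK\Sigma).
\end{align*}
The terms in $f$ and $g$ are bounded by $\|(g,f,\eps f_t)\|_1$.

Each parenthesis has the form $K_xF_1-K_tF_2$, with $(F_1,F_2)=(\Sigma,U)$ or $(\Lambda U,K\Sigma)$. We apply Lemma \ref{bilinear} to it. With $G=G_1$ or $G=G_2$ respectively,
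\begin{align*}
\Gamma_1&=Lv_x\otimes F_1-Lv_t\otimes F_2=G+R_1\otimes F_1,\\
\Gamma_2&=P_x\otimes F_1-P_t\otimes F_2=-G+R_2\otimes F_1-R_3\otimes F_2 .
\end{align*}
Together with \eqref{m1}, this proves \eqref{m2}.
\end{proof}

\section{Uniform estimates for the full Navier--Stokes system}\label{sec3}
We use the following classical result \cite{KS,Kaz}. If $(v_0-1,u_0,\theta_0-1)\in H^1$ and $v_0,\theta_0$ have positive lower bounds, then \eqref{NS} has a unique global strong solution. On bounded time intervals, $v$ and $\theta$ stay between positive constants. Higher regularity is propagated in the usual way. Thus, for data in $H^\infty=\bigcap_mH^m$, the map $t\mapsto(v-1,u,\theta-1)$ is smooth on $[0,\infty)$ with values in every $H^m$.

The aim of this section is the following theorem.

\begin{theorem}\label{thm3}
There is $\delta_1=\delta_1(b)>0$ with the following property. Let $0<\eps\le\eps_0$, $0<\delta\le\delta_1$, and $(v_0-1,u_0,\theta_0-1)\in H^\infty$ with
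\begin{equation}\label{sdata}
\|(v_0-1,u_0,\theta_0-1)\|_{L^2}+|(v_0',u_0',\theta_0'',\eps u_0'')|_1\le\delta .
\end{equation}
Then, for every $T>0$, the solution of \eqref{NS} satisfies
\begin{equation}\label{unif}
\|(v-1,u,\theta-1)\|_\infty+\|(v_x,u_x,\theta_x,u_t)\|_{L^\infty_tL^1_x}+\|\theta_t\|_{6/5}+\|(h_t,h_x)\|_1\lesssim\delta .
\end{equation}
\end{theorem}
\begin{proof}
Put $P=-\sigma$, and introduce
\[
Z=\theta_t,\qquad Q=h_t+b\sigma u_t,\qquad\nu_1=\sigma_tu_x-\sigma_xu_t,\qquad\nu_2=v_t\sigma_x-v_x\sigma_t .
\]
A subscript $0$ denotes the value at $t=0$. From \eqref{sdata},
\begin{equation}\label{init}
\|(v_0-1,u_0,\theta_0-1,\sigma_0+1,h_0,\eps u_0')\|_{L^\infty}+|(\sigma_0',Z_0)|_1\lesssim\delta .
\end{equation}
Differentiating $v\sigma=\eps v_t-\theta$ gives, with $L$ as in \eqref{LK},
\begin{equation}\label{Lv}
Lv_t=\sigma_t+Z/v,\qquad Lv_x=\sigma_x+h .
\end{equation}

\emph{Step 1: extension to negative times.} Let $\iota>0$ be small. Below, $o(1)$ denotes a quantity that tends to $0$ as $\iota\to0$, uniformly in $x$, for fixed $\eps$ and fixed data. These quantities depend only on the solution on $[0,1]$. We choose $\iota$ so that all of them are at most $\delta$.

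For $w\in\{u,P\}$, let
\[
\hat w=w_0\quad(t\le0),\qquad \hat w=w_0+\chi(t/\iota)(w-w_0)\quad(t\ge0).
\]
With $\chi_\eps(t)=\chi(1+t/\eps)$, set
\[
V=\chi_\eps\hat u_x,\qquad U=\hat u_t+\beta\chi_\eps\hat u,\qquad\hat v(t)=v(\iota)+\int_\iota^tV .
\]
These functions are smooth, and $V=U=0$ for $t\le-\eps$. For $t\ge\iota$ we have $(\hat v,\hat P)=(v,P)$, $V=u_x$ and $U=u_t+\beta u$. We shall apply Lemma \ref{main} with the coefficients $(\hat v,\hat P)$, and we adopt its notation. Since $\hat u_t=0$ for $t\le0$,
\begin{equation}\label{f}
f=\chi_\eps'u_0',\qquad\|(f,\eps f_t)\|_1\lesssim\delta .
\end{equation}

\emph{The region $t\le0$.} Here $\hat v=v_0+O(\eps|u_0'|)+o(1)$ and $\Sigma=(\eps\chi_\eps'+P_0\chi_\eps)u_0'/\hat v$. Hence
\begin{equation}\label{neg}
|R_1|+|R_2|+|R_3|+\eps|g|\lesssim\varrho(x):=|u_0|+|u_0'|+|v_0'|+|\sigma_0'|+\eps|u_0''|+o(1),
\end{equation}
and $|\varrho|_1\lesssim\delta$. Moreover $g=0$ for $t\le-\eps$.

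\emph{The strip $0\le t\le\iota$.} The functions $R_i$ and $g-\hat u_{tt}$ are bounded independently of $\iota$, and $\int_0^\iota|\hat u_{tt}|\,dt\lesssim|\sigma_0'|+o(1)$. Together with \eqref{neg}, this gives
\begin{equation}\label{strip}
\|g\mathbf 1_{t\le\iota}\|_1\lesssim\delta,\qquad\la R_i\mathbf 1_{0\le t\le\iota}\otimes B\ra\le o(1)\|B\|_{L^\infty_xL^1_t}\quad\text{for all }B .
\end{equation}
In the strip, the solution and its derivatives differ from their initial values by $o(1)$. In particular, the strip contributes $o(1)$ to the $L^1$ norms of $\sigma_t$, $\nu_1$ and $\nu_2$.

\emph{The region $t\ge\iota$.} By \eqref{Lv},
\begin{equation}\label{R}
\Sigma=\sigma_t+Z/v,\qquad R_1=h-\beta u,\qquad R_2=\beta u,\qquad R_3=Z/v .
\end{equation}
Since $u_{tt}=\sigma_{tx}$ and $2\beta=b$, we have $g=bu_t+\beta^2u-(Z/v)_x$. Also
\begin{equation}\label{Zx}
Z_x=(vh)_t=vQ+hu_x-bv\sigma\sigma_x\qquad(t\ge0).
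\end{equation}
Therefore
\begin{equation}\label{g}
g=b(1+\sigma)u_t+\beta^2u-Q-\frac{hu_x}v+\frac{Zv_x}{v^2}\qquad(t\ge\iota).
\end{equation}
The term linear in $u_t$ has cancelled. This is the purpose of the correction $\beta u$ in $U$.

\emph{Step 2: the bootstrap quantity.} For $T\ge-\eps$ put
\[
M=M(T)=\delta+\cN+\|Z\|_{6/5}+\|Q\|_{6/5}.
\]
This is a continuous function of $T$, and $M(-\eps)=\delta$. Assume that
\begin{equation}\label{boot}
M(T)\le1,\qquad|v-1|+|\theta-1|+|\sigma+1|\le\eta_0\quad\text{for }0\le t\le T .
\end{equation}
Then $(\hat v,\hat P)$ satisfies \eqref{hyp}. For $t\le\iota$ this follows from \eqref{init}, and for $t\ge\iota$ we use $\eps v_t=v\sigma+\theta$.

The entropy identity for \eqref{NS} is
\begin{equation}\label{entid}
\frac d{dt}\int_\R\Big(\frac{u^2}2+v-1-\log v+\frac{\theta-1-\log\theta}b\Big)dx+\int_\R\Big(\frac{\eps u_x^2}{v\theta}+\frac{\theta_x^2}{bv\theta^2}\Big)dx=0 .
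\end{equation}
Since $v(\sigma+1)=\eps u_x+v-\theta$, it gives
\begin{equation}\label{low}
\sup_{0\le t\le T}\|(v-1,u,\theta-1)(t)\|_{L^2}+\|(u,\theta-1,\sigma+1,h)\|_1\lesssim\delta .
\end{equation}

We claim that
\begin{equation}\label{all}
\begin{aligned}
&\|(v-1,u,\theta-1,\sigma+1)\|_\infty+\|(v_x,u_x,\theta_x,u_t)\|_{L^\infty_tL^1_x}\\
&\qquad+\|(\sigma_t,h_t,h_x)\|_1+\|h\|_{L^1_xL^\infty_t}+\|(h,Z)\|_{L^1_tL^\infty_x}\lesssim M .
\end{aligned}
\end{equation}
We verify this in order.
\begin{enumerate}
\item The bound on $u_x$ is contained in \eqref{m1}. With \eqref{low} it bounds $\|u\|_\infty$. Then \eqref{m1} bounds $u_t=U-\beta u$ and $\sigma_t=\Sigma-Z/v$.
\item We have $h_t=Q-b\sigma u_t$ and $h_x=Z-b\sigma u_x$, so $\|(h_t,h_x)\|_1\lesssim M$. With \eqref{low} and \eqref{init}, this bounds both mixed norms of $h$, and hence $\theta_x=vh$.
\item By \eqref{Zx}, $\|Z_x\|_1\lesssim M$. This bounds $Z$ in $L^1_tL^\infty_x$.
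\item The formula $\hat v_x=L^{-1}(U+R_1)$, with \eqref{neg} and \eqref{R}, bounds $v_x$. The strip contributes $o(1)$.
\item At each time, $v-1$, $\theta-1$ and $\sigma+1$ are now bounded by $CM$ in $W^{1,1}$ of every unit interval. This bounds them in $L^\infty$.
\end{enumerate}

\emph{Step 3: the acoustic waves.} By \eqref{strip}, \eqref{g}, \eqref{low} and \eqref{all},
\[
\|g\|_1\lesssim\delta+\|Q\|_{6/5}+M^2 .
\]
Outside the strip, $R_1$ and $R_2$ are bounded by $CM$ in $L^1_xL^\infty_t$. The same holds for $R_3$ on $t\le0$, while on $t\ge\iota$ it is bounded by $CM$ in $L^1_tL^\infty_x$. Hence \eqref{prod}, \eqref{m1} and \eqref{strip} give
\begin{equation}\label{rem}
\la(R_1,R_2)\otimes(\Sigma,\Lambda U)\ra+\la R_3\otimes(U,K\Sigma)\ra\lesssim M^2 .
\end{equation}
By \eqref{m2} and \eqref{f},
\begin{equation}\label{N}
\cN\lesssim\delta+\|Q\|_{6/5}+M^2 .
\end{equation}

We next bound the Jacobians. For $t\ge\iota$,
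\[
\nu_1=(\Sigma-Z/v)V-(U-\beta u)^2,\qquad\nu_2=V(U-\beta u)-v_x(\Sigma-Z/v).
\]
Use $V=K(K\Sigma)=L^{-1}\Sigma$, $U=K(\Lambda U)$ and $v_x=L^{-1}(U+R_1)$. The leading terms become
\begin{align*}
\Sigma V-U^2&=-\int_{-\infty}^tK(t,r)\,G_2(t,r)\,dr,\\
VU-v_x\Sigma&=\int_{-\infty}^tL^{-1}(t,r)\,(G_1-\Sigma\otimes R_1)(t,r)\,dr .
\end{align*}
They are $O(M^2)$ in $\|\cdot\|_1$, by \eqref{diag}, \eqref{m1} and \eqref{rem}. The remaining terms are $O(M^2)$ by \eqref{all}. Thus
\begin{equation}\label{jac}
\|(\nu_1,\nu_2)\|_1\lesssim\delta+M^2 .
\end{equation}

\emph{Step 4: the temperature.} For $t\ge0$ define
\[
I=(v-1)Q-Zu,\qquad J=hu_x-bv\sigma\sigma_x+Zu,\qquad F=hu_t-bv\sigma\sigma_t+Qu .
\]
We check that \eqref{ZQ} holds with $f_1=b\nu_1$ and $f_2=bu\nu_1-b\sigma\nu_2$.

The first equation follows by differentiating $Z=h_x+b\sigma u_x$ in time, since $(\sigma u_x)_t=(\sigma u_t)_x+\nu_1$. The second is \eqref{Zx}. For the third, note that $h_tu_x-h_xu_t=Qu_x-Zu_t$. Hence
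\begin{align*}
(hu_x)_t&=(hu_t)_x+Qu_x-Zu_t,\\
(v\sigma\sigma_x)_t&=(v\sigma\sigma_t)_x+\sigma\nu_2,\\
(Zu)_t&=uQ_x+bu\nu_1+Zu_t .
\end{align*}
Combining these three lines gives $J_t=F_x+f_2$.

By \eqref{all} and \eqref{init},
\[
\|I\|_{6/5}+\|J-b\sigma_x\|_1+\|F-b\sigma_t\|_1\lesssim M^2,\qquad|(Z_0,J_0)|_1\lesssim\delta .
\]
The remaining linear terms $Z$, $\sigma_x$ and $\sigma_t$ are derivatives of $\theta-1$ and $\sigma+1$. By \eqref{interp}, \eqref{init}, \eqref{low} and \eqref{all},
\[
[Z]+[\sigma_x]+[\sigma_t]\le C\lambda^{1/4}M+C_\lambda\delta .
\]
Lemma \ref{endpoint} and \eqref{jac} now give
\begin{equation}\label{ZQest}
\|Z\|_{6/5}+\|Q\|_{6/5}\le C_\lambda\delta+C\lambda^{1/4}M+CM^2 .
\end{equation}

\emph{Step 5: conclusion.} Combine \eqref{N} and \eqref{ZQest}, and fix $\lambda$ small. Under \eqref{boot} we obtain
\[
M\le C_2(\delta+M^2),
\]
where $C_2\ge1$ depends only on $b$. For small $\delta_1$, continuity in $T$ gives $M(T)\le2C_2\delta$ as long as \eqref{boot} holds. By \eqref{all}, both inequalities in \eqref{boot} are then strict. So \eqref{boot} holds for all $T$, and \eqref{unif} follows from \eqref{all}.
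\end{proof}

\section{Global existence for the Euler--Fourier system}\label{sec4}
\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
We may assume $\delta>0$. Convolve the data with a standard mollifier of width $\eps$. By \eqref{data}, the new data satisfy \eqref{sdata} with $C\delta$ in place of $\delta$. For small $\delta_0$, Theorem \ref{thm3} applies to the corresponding solutions $(v^\eps,u^\eps,\theta^\eps)$. By \eqref{unif} and \eqref{entid}, they satisfy \eqref{est}, and $\theta^\eps_x$ is bounded in $L^2((0,\infty)\times\R)$.

By \eqref{unif}, $v^\eps$ and $u^\eps$ are uniformly Lipschitz in time with values in $L^1_{loc}$. Likewise, $\theta^\eps$ is uniformly H\"older continuous in time with values in $L^1_{loc}$. The theorems of Helly and Ascoli give a subsequence with
\[
(v^\eps,u^\eps,\theta^\eps)\to(v,u,\theta)\ \text{ in }C([0,\infty);L^1_{loc}),\qquad\theta_x^\eps\rightharpoonup\theta_x\ \text{ in }L^2 .
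\]
The limit takes the initial data. By lower semicontinuity, it satisfies \eqref{est} and the stated bound on the variation of $\theta_x/v$.

In conservation form, the last equation of \eqref{NS} is
\[
\Big(\frac\theta b+\frac{u^2}2\Big)_t=\Big(\sigma u+\frac hb\Big)_x .
\]
Since $\eps u^\eps_x\to0$ in $L^1_{loc}$, the limit solves \eqref{EF}. The approximate solutions also satisfy
\begin{equation}\label{prodn}
\Big(\log v+\frac{\log\theta}b\Big)_t-\Big(\frac{\theta_x}{bv\theta}\Big)_x=\frac{\theta_x^2}{bv\theta^2}+\frac{\eps u_x^2}{v\theta}.
\end{equation}
Weak lower semicontinuity gives \eqref{ent}. By \eqref{entid} and \eqref{prodn}, the left side of \eqref{ent} is a nonnegative measure of finite mass on $(0,\infty)\times\R$.

It remains to prove \eqref{decay}. Let $t_n\to\infty$ and $y_n\in\R$, and consider the translates $(v,u,\theta)(t_n+\cdot,y_n+\cdot)$. They obey the same bounds as above. A subsequence therefore converges in $C(\R;L^1_{loc})$ to some $(\bar v,\bar u,\bar\theta)$, with $(\bar v-1,\bar u,\bar\theta-1)\in L^\infty(\R;L^2)$. This limit solves the first two equations of \eqref{EF}.

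The translates of $\theta_x$ tend to zero in $L^2_{loc}$, so $\bar\theta=1$. The translates of the finite measure in \eqref{ent} tend to zero locally, so $(\log\bar v)_t=0$. Then $\bar u_x=\bar v_t=0$, and hence $\bar u=0$. Finally $(1/\bar v)_x=0$, and hence $\bar v=1$. Since the sequences $t_n$ and $y_n$ were arbitrary, \eqref{decay} follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} S. Bianchini and A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, Ann. of Math. 161 (2005), 223--342.
\bibitem{CKV} G. Chen, M.-J. Kang and A. F. Vasseur, From Navier--Stokes to BV solutions of the barotropic Euler equations, arXiv:2401.09305.
\bibitem{CHHN} K. Chen, L. K. Ha, R. Hu and Q.-H. Nguyen, Global well-posedness of the 1d compressible Navier--Stokes system with rough data, arXiv preprint (2022).
\bibitem{Da} C. M. Dafermos, A system of hyperbolic conservation laws with frictional damping, Z. Angew. Math. Phys. 46 (1995), S294--S307.
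\bibitem{DH} C. M. Dafermos and L. Hsiao, Development of singularities in solutions of the equations of nonlinear thermoelasticity, Quart. Appl. Math. 44 (1986), 463--474.
\bibitem{DG} G. Da Prato and P. Grisvard, Sommes d'op\'erateurs lin\'eaires et \'equations diff\'erentielles op\'erationnelles, J. Math. Pures Appl. 54 (1975), 305--387.
\bibitem{EM} B. Engquist and A. Majda, Absorbing boundary conditions for the numerical simulation of waves, Math. Comp. 31 (1977), 629--651.
\bibitem{FM} L. Fan and A. Matsumura, Asymptotic stability of a composite wave of two viscous shock waves for a one-dimensional system of non-viscous and heat-conductive ideal gas, J. Differential Equations 258 (2015), 1129--1157.
\bibitem{Gl} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, Comm. Pure Appl. Math. 18 (1965), 697--715.
\bibitem{GJ} P. Gonin-Joubert, Vanishing conductivity limit for the 1D compressible Navier--Stokes system, arXiv:2604.09099.
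\bibitem{HJ} B. Haspot and A. Jana, Vanishing viscosity limit for $n\times n$ hyperbolic system of conservation laws in 1-d with nonlinear viscosity: Part I, arXiv:2512.15620.
\bibitem{HM} W. J. Hrusa and S. A. Messaoudi, On formation of singularities in one-dimensional nonlinear thermoelasticity, Arch. Rational Mech. Anal. 111 (1990), 135--151.
\bibitem{KM} S. Karlin and J. McGregor, Coincidence probabilities, Pacific J. Math. 9 (1959), 1141--1164.
\bibitem{Kaw} S. Kawashima, Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics, Thesis, Kyoto University, 1983.
\bibitem{Kaz} A. V. Kazhikhov, Cauchy problem for viscous gas equations, Siberian Math. J. 23 (1982), 44--49.
\bibitem{KS} A. V. Kazhikhov and V. V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, J. Appl. Math. Mech. 41 (1977), 273--282.
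\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, Linear and Quasilinear Equations of Parabolic Type, Amer. Math. Soc., 1968.
\bibitem{Li} T. Lindvall, Lectures on the Coupling Method, Wiley, 1992.
\bibitem{LY} T.-P. Liu and S.-H. Yu, Navier--Stokes equations in gas dynamics: Green's function, singularity, and well-posedness, Comm. Pure Appl. Math. 75 (2022), 223--348.
\bibitem{Se} D. Serre, Five open problems in compressible mathematical fluid dynamics, Methods Appl. Anal. 20 (2013), 197--210.
\bibitem{Sl} M. Slemrod, Global existence, uniqueness, and asymptotic stability of classical smooth solutions in one-dimensional non-linear thermoelasticity, Arch. Rational Mech. Anal. 76 (1981), 97--133.
\bibitem{WYZ} H. Wang, S.-H. Yu and X. Zhang, Global well-posedness of compressible Navier--Stokes equation with $BV\cap L^1$ initial data, Arch. Rational Mech. Anal. 245 (2022), 375--477.
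\end{thebibliography}
\end{document}
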